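\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mytheorem}{Theorem}
\newtheorem{mycorollary}[mytheorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\AAA}{\mathcal A}
\newcommand{\BBB}{\mathcal B}
\newcommand{\CCC}{\mathcal C}
\newcommand{\LLL}{\mathcal L}
\newcommand{\MMM}{\mathcal M}
\newcommand{\OOO}{\mathcal O}
\newcommand{\RRR}{\mathcal R}
\newcommand{\TTT}{\mathcal T}
\newcommand{\YYY}{\mathcal Y}
\newcommand{\cloQ}{\overline{\Q}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\Aut}{Aut}
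\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Galois action on simply connected surfaces]{The Galois action on deformation classes of simply connected surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the absolute Galois group of $\Q$ acts faithfully on connected components of the moduli space of simply connected surfaces of general type. More precisely, every number field $F$ is the field of definition of such a component, and the $[F:\Q]$ conjugate components consist of mutually homeomorphic surfaces. Our surfaces are iterated double coverings of a blown-up plane attached to a rigid line arrangement. The main step is to show that this structure persists in the whole deformation class.
\end{abstract}

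\maketitle

\section{Introduction}\label{sec:intro}

By a \emph{canonical surface} we mean a normal projective surface with at worst rational double points and with ample canonical class. Two complex minimal surfaces of general type are deformation equivalent if and only if their canonical models lie in the same connected component of Gieseker's moduli space $\MMM$ \cite{Gi}. This space is a disjoint union of quasi-projective schemes over $\Q$. Hence the conjugation $X\mapsto X^\sigma$ by $\sigma\in\Aut(\C)$ induces an action of $\Gal(\cloQ/\Q)$ on the set $\pi_0(\MMM)$ of connected components of $\MMM\otimes\C$.

Bauer, Catanese and Grunewald \cite{BCG} proved that this action is faithful; see also \cite{GJ}. Their surfaces are free quotients of products of curves, whose deformation classes are controlled by their fundamental groups. This leaves the question whether every Galois automorphism is already detected by simply connected surfaces. We answer it as follows; the proof is completed in \S\ref{subsec:proofmain}.

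\begin{mytheorem}\label{thm:main}
Let $F\subset\C$ be a number field. There exists a smooth projective surface $X$ with ample canonical class, defined over $F$, such that the following hold for every $\sigma\in\Aut(\C)$.
\begin{enumerate}
\item The complex surface $X^\sigma$ is simply connected.
\item $X^\sigma$ is deformation equivalent to $X$ if and only if $\sigma$ is the identity on $F$.
\end{enumerate}
\end{mytheorem}

Let $\pi_0^{\rm sc}(\MMM)\subset\pi_0(\MMM)$ be the Galois-stable set of those components which, together with all their conjugates, parametrize simply connected surfaces.

\begin{mycorollary}\label{cor:main}
{\rm (1)} The action of $\Gal(\cloQ/\Q)$ on $\pi_0^{\rm sc}(\MMM)$ is faithful.

{\rm (2)} Let $X$ be the surface constructed for Theorem~\ref{thm:main}. If a surface deformation equivalent to $X$ has a model over a subfield $k\subset\C$, then $k$ contains $F$.

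{\rm (3)} The $[F:\Q]$ conjugates of $X$ belong to distinct deformation classes. Any two of them are related by an orientation-preserving homeomorphism that preserves the canonical class.
\end{mycorollary}

\begin{proof}
For (1), choose $F$ on which the given automorphism is not the identity. In (2), every element of $\Aut(\C/k)$ preserves the deformation class of $X$, and so fixes $F$. The first assertion of (3) is immediate.

By comparison with \'etale cohomology, the unimodular lattices $H^2(X,\Z)$ and $H^2(X^\sigma,\Z)$ become isometric over every $\Z_l$, compatibly with the canonical classes. Their signatures agree, being determined by the Chern numbers, and $b^+,b^-\ge2$ by Remark~\ref{rem:betti}. Hence the two lattices are isometric. The two canonical classes have the same square and divisibility, and their primitive parts are both characteristic or both not. By Wall \cite{Wa} some isometry matches them, and by Freedman \cite{Fr} this isometry is induced by a homeomorphism.
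\end{proof}

If $F\not\subset\R$, then $X$ is not deformation equivalent to its complex conjugate, although the two have the same underlying oriented smooth manifold. We do not decide whether the other conjugates are diffeomorphic to $X$.

We now describe the surfaces. An \emph{arrangement} is a finite set $\AAA$ of at least two lines in $\P^2$. Let $m(p)$ be the number of lines of $\AAA$ through a point $p$. We call $p$ a \emph{vertex} if $m(p)\ge2$, and we write
$$
n:=|\AAA|,\qquad \mu:=\max_p m(p),\qquad t(L):=\text{the number of vertices on }L .
$$
Note that
\begin{equation}\label{eq:t}
t(L)\ge (n-1)/(\mu-1)\qquad\text{for every }L\in\AAA .
\end{equation}
We say that $\AAA$ is \emph{rigid} if every small continuous motion of its lines in which concurrent lines stay concurrent is induced by projective transformations.

Let $Z\to\P^2$ be the blowing-up of all vertices, and let $D\subset Z$ be the sum of the strict transforms of the lines. The divisor $D$ is smooth. Fix a rational $2$-form $\eta\neq0$ on $Z$, take $K_Z=\dv(\eta)$, and define
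$$
H:=K_Z+\tfrac34D,\qquad
R:=\bigoplus_{d\ge0}H^0(Z,\fl{dH})\,T^d\;\subset\;\C(Z)[T].
$$
If $n\ge10\mu$, then $H$ is ample (Lemma~\ref{lem:ample}), and so $R$ is finitely generated. Fix a finite homogeneous presentation of $R$, and integers $k_1,\dots,k_4$ such that
\begin{equation}\label{eq:k}
\begin{gathered}
k_1\text{ exceeds the degrees of all generators and relations of }R,\\
k_{i+1}>2k_i\quad(i=1,2,3).
\end{gathered}
\end{equation}
Let $k\supset\C$ be a field. A graded $k$-algebra is a \emph{tower over $R\otimes k$} if it is isomorphic to the last term $A_4$ of a sequence
$$
A_0=R\otimes k,\qquad A_i=A_{i-1}[z_i]/(z_i^2-s_i)\quad(i=1,\dots,4),
$$
where $\deg z_i=k_i$ and $s_i\in A_{i-1}$ is homogeneous of degree $2k_i$. We write
$$
a:=1+k_1+k_2+k_3+k_4,\qquad A(Y,\LLL):=\bigoplus_{d\ge0}H^0(Y,\LLL^{d}).
$$
Theorem~\ref{thm:main} rests on the next result, proved in \S\ref{subsec:prooftower}.

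\begin{mytheorem}\label{thm:tower}
Let $\AAA$ be a rigid arrangement with $n\ge10\mu$. Let $X$ be a smooth simply connected projective surface with an ample line bundle $\LLL_X$ such that $A(X,\LLL_X)$ is a tower over $R$. Then $\omega_X\cong\LLL_X^a$. Every canonical surface $Y$ in the connected component of $X$ has a unique line bundle $\LLL_Y$ with $\omega_Y\cong\LLL_Y^a$, and $A(Y,\LLL_Y)$ is a tower over $R$.
\end{mytheorem}

Thus the arrangement is an invariant of the deformation class. The delicate point is that a limit of towers is again a tower. We obtain this by taking every branch divisor proportional to $K_Z+\frac34D$. All intermediate quotients of a degeneration are then log canonical models, and such models are unique.

In \S\ref{sec:arr} we encode an algebraic number in an arrangement. The pair $(Z,D)$ and the ring $R$ are studied in \S\ref{sec:pair}, and simply connected towers are constructed in \S\ref{sec:towers}. Both theorems are proved in \S\ref{sec:proofs}.

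Conjugate varieties that are not homeomorphic were found by Serre \cite{Se}. Easton and Vakil \cite{EV} proved that the Galois action on the \emph{irreducible} components of $\MMM$ is faithful. The idea of taking coverings of a plane blown up along an incidence configuration is taken from \cite{EV} and \cite{Va}. The encoding of equations by incidences goes back to von Staudt and Mn\"ev \cite{Mn}.

Homeomorphic simply connected surfaces in different connected components were given by Catanese \cite{Ca86} and Manetti \cite{Ma}, and diffeomorphic ones by Catanese and Wajnryb \cite{CW}. Those families are specified by the degrees of their branch curves, so each of them is Galois-invariant. The strategy of proving that a family of iterated double coverings is open and closed in $\MMM$ is that of \cite{Ma}. Surfaces with infinite fundamental group that are not deformation equivalent to their complex conjugates appear in \cite{KK} and \cite{Ca03}.

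For a graded ring $A$, we denote by $U(A)$ the complement in $\Spec A$ of the zero set of the irrelevant ideal. It carries an action of $\Gm$ with quotient $\Proj A$.

\section{Line arrangements}\label{sec:arr}

\subsection{Statement}
We use affine coordinates $(x,y)$ on $\P^2$. Let $\alpha\neq0,1$ be an algebraic number. On the line $y=0$, consider
$$
P_1:=(0,0),\quad P_2:=(1,0),\quad P_3:=(\alpha,0),\quad P_4:=\text{the point at infinity}.
$$
A subset $\TTT$ of an arrangement $\AAA$ is called \emph{saturated} if it has the following two properties.
\begin{itemize}
\item[(S1)] $\TTT$ contains every $L\in\AAA$ for which $t(L)$ is even.
\item[(S2)] If $\TTT$ contains all but at most one of the lines through a vertex, then it contains all of them.
\end{itemize}

\begin{proposition}\label{prop:arr}
There exists an arrangement $\AAA$ of lines defined over $\Q(\alpha)$ such that
\begin{enumerate}
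\item $\AAA$ is rigid,
\item $n\ge10\mu$,
\item $m(P_4)>m(P_3)>m(P_2)>m(P_1)>m(p)$ for all other points $p$, and
\item the only saturated subset of $\AAA$ is $\AAA$ itself.
\end{enumerate}
\end{proposition}

\subsection{Rigid arrangements}
We say that a line is \emph{determined} by $\AAA$ if it contains two distinct vertices of $\AAA$. Adding a determined line to a rigid arrangement gives a rigid arrangement. The four lines $x=0$, $x=1$, $y=0$, $y=1$ form a rigid arrangement. It is classical that every line defined over $\Q$ is reached from them by adding determined lines finitely many times.

\begin{lemma}\label{lem:horner}
Any finite set of lines defined over $\Q$ is contained in a rigid arrangement of lines defined over $\Q(\alpha)$ that has $P_1,\dots,P_4$ among its vertices.
\end{lemma}

\begin{proof}
Let $\lambda^e+c_1\lambda^{e-1}+\dots+c_e$ be the minimal polynomial of $\alpha$. Define $u_0:=1$ and $u_i(\lambda):=\lambda u_{i-1}(\lambda)+c_i$, so that $u_e$ is this polynomial. Starting from the four lines above, add determined lines until we have the given lines, the line at infinity, and the lines $y=x$ and $y=x-c_i$. Then add
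$$
x=\alpha,\qquad y=\alpha,\qquad y=\alpha x,\qquad y=\alpha u_{i-1}(\alpha),\qquad x=u_i(\alpha)\qquad(1\le i\le e).
$$

Consider a small motion preserving concurrency. After a projective transformation, all lines of the first stage are fixed. Horizontal lines then stay horizontal, and vertical lines stay vertical. Say that $x=\alpha$ moves to $x=\lambda$.

The line $y=\alpha$ passes through the intersection of $x=\alpha$ and $y=x$, so it moves to $y=\lambda$. The line $y=\alpha x$ joins $(0,0)$ and $(1,\alpha)$, so it moves to $y=\lambda x$. Suppose that $x=u_{i-1}(\alpha)$ moves to $x=u_{i-1}(\lambda)$. Intersecting with $y=\alpha x$, we find that $y=\alpha u_{i-1}(\alpha)$ moves to $y=\lambda u_{i-1}(\lambda)$. Intersecting next with $y=x-c_i$, we find that $x=u_i(\alpha)$ moves to $x=u_i(\lambda)$.

But $x=u_e(\alpha)$ is the fixed line $x=0$. Hence $u_e(\lambda)=0$, and so $\lambda=\alpha$ by continuity.
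\end{proof}

For $j\in\Z$, let $\ell_j$ be the line $x+jy+j^3=0$. We call these lines \emph{special}. At most three special lines pass through a point, and distinct lines $\ell_i,\ell_j,\ell_{j'}$ are concurrent if and only if $i+j+j'=0$. For $j\ge5$, the line $\ell_j$ therefore joins the two distinct points $\ell_{-1}\cap\ell_{1-j}$ and $\ell_{-2}\cap\ell_{2-j}$. The same holds with all signs reversed. Consequently, if a rigid arrangement contains $\ell_{-4},\dots,\ell_4$, then it stays rigid when
\begin{equation}\label{eq:order}
\ell_5,\ \ell_{-5},\ \ell_6,\ \ell_{-6},\ \dots
\end{equation}
are added one after another.

\subsection{Proof of Proposition~\ref{prop:arr}}
Let $\AAA_0$ be an arrangement given by Lemma~\ref{lem:horner} that contains $\ell_{-4},\dots,\ell_4$, and let $\nu:=|\AAA_0|$. Add a long initial segment of \eqref{eq:order}. All multiplicities remain at most $\nu+3$. By \eqref{eq:t}, a line not containing $P_i$ now carries as many vertices as we wish. Hence there are as many determined lines through $P_i$ as we wish.

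For each $i$, add non-special determined lines through $P_i$ until exactly $\nu+4i+4$ non-special lines pass through $P_i$. Such a new line contains no other $P_{i'}$, because $y=0$ is already present. Let $\BBB$ be the resulting set of non-special lines, and let $b:=|\BBB|$. A point other than $P_1,\dots,P_4$ lies on at most $\nu+4$ lines of $\BBB$.

Continuing along \eqref{eq:order}, we obtain rigid arrangements
$$
\AAA=\BBB\cup\{\ell_j\mid -N\le j\le N'\},\qquad N'\in\{N,N+1\}.
$$
They satisfy (3) and $\mu\le\nu+23$, and so they satisfy (2) when $N$ is large. Define
$$
J:=2b+3,\qquad J':=2J+2b+1 .
$$
At each step $t(\ell_J)$ grows by at most one, and it tends to infinity. We can therefore stop at a stage where (2) holds, $t(\ell_J)$ is even, $N>J'$, and $t(L)>b+J+J'$ for all $L$.

Let $\TTT$ be saturated. By (S1) it contains $\ell_J$. We will use that at most $b$ points of a special line lie on lines of $\BBB$.

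Suppose $J\le j\le N'$, and let $i\neq j$ belong to the set $I:=\{N-J+1,\dots,N\}$. Then $i+j>N$, so $\ell_i\cap\ell_j$ lies on no third special line of $\AAA$. Thus $\ell_i\cap\ell_j$ is a vertex of multiplicity $2$ for all but at most $b+1$ indices $i\in I$. Since $|I|>2b+2$, there is an $i\in I$ such that both $\ell_i\cap\ell_J$ and $\ell_i\cap\ell_j$ have multiplicity $2$. Applying (S2) twice, we get $\ell_j\in\TTT$.

Suppose $-N\le j\le-J'$. For $J\le i\le J+b$, the index $i':=-j-i$ satisfies $J+b<i'\le N$. The $b+1$ points $\ell_j\cap\ell_i\cap\ell_{i'}$ are distinct, so one of them lies on no line of $\BBB$. By (S2) we get $\ell_j\in\TTT$.

At most $b+J+J'$ lines remain. Each of them has a vertex lying on none of the other remaining lines, and hence belongs to $\TTT$. This proves (4). \qed

\section{The pair $(Z,D)$ and its graded ring}\label{sec:pair}

In this section $\AAA$ is an arrangement with $n\ge10\mu$. We denote by $E_p$ the exceptional curve over a vertex $p$, and by $h$ the pull-back of the class of a line. A line of $\AAA$ and its strict transform are denoted by the same letter. We have
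$$
K_Z\sim-3h+\sum E_p,\qquad D\sim nh-\sum m(p)E_p,\qquad L^2=1-t(L),
$$
and $t(L)\ge10$ by \eqref{eq:t}.

\subsection{Isomorphisms and deformations}

\begin{lemma}\label{lem:ample}
The $\Q$-divisor $H$ is ample.
\end{lemma}

\begin{proof}
We have $4H\cdot E_p=3m(p)-4>0$ and $4H\cdot L=t(L)-9>0$. Moreover
$$
4H\equiv(3-12/n)D+\sum\bigl(4-12\,m(p)/n\bigr)E_p .
$$
All coefficients on the right are positive, and the support meets every curve on $Z$. Nakai's criterion applies.
\end{proof}

\begin{lemma}\label{lem:isom}
Let $\AAA'$ be an arrangement with the same $n$ and $\mu$ as $\AAA$. Then every isomorphism $(Z,D)\to(Z',D')$ of the associated pairs is induced by a projective transformation taking $\AAA$ to $\AAA'$.
\end{lemma}

\begin{proof}
Let $C\sim dh-\sum c_pE_p$ be a $(-1)$-curve different from all $E_p$. Then $d\ge1$, $c_p\ge0$ and $\sum c_p=3d-1$. Hence
$$
D\cdot C\ge nd-\mu(3d-1)>\mu .
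$$
So the $E_p$ are exactly the $(-1)$-curves $C$ with $D\cdot C\le\mu$, and the isomorphism descends to $\P^2$.
\end{proof}

\begin{lemma}\label{lem:rigidpair}
Suppose that $\AAA$ is rigid. Let $(Z_s,D_s)$ be a smooth proper holomorphic family of pairs over a disc, with central fiber $(Z,D)$. Then $(Z_s,D_s)\cong(Z,D)$ for small $s$.
\end{lemma}

\begin{proof}
Since $H^2(Z,\OOO)=0$ and $H^1(Z,\OOO(h))=0$, the bundle $\OOO(h)$ and its sections extend. They define a family of birational morphisms $Z_s\to\P^2$. The curves $E_p$ extend to families of $(-1)$-curves \cite{Ko}, which are contracted to distinct points $p_s$. Comparing second Betti numbers, we see that $Z_s$ is the blowing-up of these points.

Intersection numbers are constant in the family. Hence the components of $D_s$ are the strict transforms of lines $L_s$, and $p_s\in L_s$ whenever $p\in L$. The assertion now follows from the rigidity of $\AAA$.
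\end{proof}

\subsection{The fundamental group}
Let $Z^\circ:=Z\setminus D$. For $L\in\AAA$, let $\gamma_L\in\pi_1(Z^\circ)$ be a meridian of $L$; it is well defined up to conjugacy. We denote by $\Gamma$ the quotient of $\pi_1(Z^\circ)$ by the normal subgroup generated by all $\gamma_L^4$.

\begin{lemma}\label{lem:Gamma}
If $\AAA$ is its only saturated subset, then $\Gamma$ is trivial.
\end{lemma}

\begin{proof}
Let $\TTT$ be the set of lines $L$ with $\gamma_L=1$ in $\Gamma$. The boundary of a thin tubular neighborhood of $L$ lies in $Z^\circ$. It is a lens space whose fundamental group has order $t(L)-1$. So $\gamma_L^{t(L)-1}=1$, which together with $\gamma_L^4=1$ gives (S1).

The curve $E_p\cap Z^\circ$ is a sphere with $m(p)$ punctures, and small loops around them are meridians of the lines through $p$. A product of conjugates of these meridians is therefore trivial, which gives (S2).

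Hence $\TTT=\AAA$. Since $Z$ is simply connected, the meridians normally generate $\Gamma$.
\end{proof}

\subsection{The ring $R$}\label{subsec:R}
The ring $R$ is a normal domain with $\Proj R=Z$, and $U(R)$ is the relative spectrum of $\bigoplus_{d\in\Z}\OOO_Z(\fl{dH})T^d$; see \cite{De}. Over $Z^\circ$ this is a principal $\Gm$-bundle.

Near a point of $D$, choose coordinates $(w,y)$ with $D=\{w=0\}$. Dividing $T$ and $\eta$ by a local equation of $K_Z$, we may assume that $K_Z$ is trivial there. With $u:=w^{-3}T^4$ and $v:=wT^{-1}$, the algebra above becomes
\begin{equation}\label{eq:local}
\OOO_Z[u^{\pm1},v]/(uv^4-w),\qquad \deg u=4,\quad\deg v=-1 .
\end{equation}
So $U(R)$ is smooth. The stabilizers in $\Gm$ have order $4$ along the divisor $v=0$, and are trivial elsewhere. In particular the graded ring $R$ determines the pair $(Z,D)$.

The form
$$
\Omega:=T^{-1}\,\eta\wedge dT/T
$$
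has degree $-1$ and generates $\omega_{U(R)}$. This is clear over $Z^\circ$. In the chart \eqref{eq:local} we have $T=uv^3$, and $\Omega$ is a unit times $du\wedge dv\wedge dy$.

\begin{lemma}\label{lem:Gor}
The ring $R$ is Gorenstein, with canonical module $R\,\Omega$.
\end{lemma}

\begin{proof}
For every $d\in\Z$ we have $\fl{dH}=K_Z+\lceil(d-1)H\rceil$. Hence $H^1(Z,\fl{dH})=0$ for $d\ge2$ by the Kawamata--Viehweg theorem, and for $d=1$ because $Z$ is rational. Serre duality exchanges $d$ and $1-d$, so the vanishing holds for all $d$. Therefore the second local cohomology of the three-dimensional normal ring $R$ vanishes, and $R$ is Cohen--Macaulay. Its canonical module is $H^0(U(R),\omega)=R\,\Omega$.
\end{proof}

These properties characterize $R$.

\begin{lemma}\label{lem:char}
Let $R'$ be a finitely generated normal graded domain of dimension $3$, with $R'_0=\C$ and $U(R')$ smooth. Suppose that $\Gm$ acts freely outside a smooth divisor, along which the stabilizers have order $4$. Let $D'$ be the image of this divisor in $Z':=\Proj R'$. If $\omega_{U(R')}$ has a generator of degree $-1$ and $(Z',D')\cong(Z,D)$, then $R'\cong R$ as graded algebras.
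\end{lemma}

\begin{proof}
Contracting the generator with the Euler vector field gives a nowhere vanishing $2$-form $\theta$ of degree $-1$. The map $g\mapsto g\theta^d$ identifies $R'_d$ with the space of rational $d$-canonical forms on $Z'$ whose pull-back to $U(R')$ is regular. On a slice at a point over $D'$, the quotient map is $(v,y)\mapsto(v^4,y)$. So regularity means that the poles are bounded by $\frac{3d}4D'$.
\end{proof}

\section{Towers}\label{sec:towers}

\subsection{The canonical class}
Let $k\supset\C$ be a field, and let $A=A_4$ be a tower over $R\otimes k$. It is a finite free $R\otimes k$-module, and hence Cohen--Macaulay of dimension $3$.

\begin{lemma}\label{lem:adj}
Suppose that $A=A(Y,\LLL)$, where $\LLL$ is an ample line bundle on a normal projective surface $Y$ over $k$. Let $f:Y\to Z\otimes k$ be the induced finite morphism, and write $z_i=\zeta_iT^{k_i}$ with $\zeta_i\in k(Y)$. Then $H^1(Y,\LLL^d)=0$ for all $d$, the rational section $T$ of $\LLL$ has divisor $f^*H$, and
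$$
\dv\bigl(f^*\eta/\zeta_1\zeta_2\zeta_3\zeta_4\bigr)=a\,f^*H .
$$
In particular $\omega_Y\cong\LLL^a$.
\end{lemma}

\begin{proof}
The vanishing holds because $A$ is Cohen--Macaulay. For $d$ large and divisible by $4$, an element $gT^d\in R$ that generates $\OOO(dH)$ at a point of $Z$ generates $\LLL^d$ at the points above it. This gives $\dv(T)=f^*H$.

The scheme $U(A)$ is a complete intersection in $U(R\otimes k)\times\A^4$. By adjunction, its dualizing sheaf is generated by
$$
\Omega/z_1z_2z_3z_4=T^{-a}\,(f^*\eta/\zeta_1\zeta_2\zeta_3\zeta_4)\wedge dT/T .
$$
On the other hand, $U(A)\to Y$ is a principal $\Gm$-bundle. Write $T=g\epsilon$, where $\epsilon$ is a local generator of $\LLL$. It follows that $g^{-a}f^*\eta/\zeta_1\zeta_2\zeta_3\zeta_4$ is a local generator of $\omega_Y$.
\end{proof}

\subsection{Simply connected towers}

\begin{proposition}\label{prop:exist}
Let $\AAA$ be as in Proposition~\ref{prop:arr}, and let $F:=\Q(\alpha)$. For suitable $k_1,\dots,k_4$ satisfying \eqref{eq:k}, there exist a smooth projective surface $X$ and an ample line bundle $\LLL_X$, both defined over $F$, such that $A(X,\LLL_X)$ is a tower over $R$ and all conjugates of $X$ are simply connected.
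\end{proposition}

\begin{proof}
We take $\eta$ over $F$, so that $R$ is defined over $F$. Choose $d_0$ such that $\fl{dH}$ is very ample for all $d\ge d_0$. For such $d$, the elements of $R_d$ have no common zero over $Z^\circ$. If also $4\mid d$, they have no common zero on $U(R)$. Choose the $k_i$ satisfying \eqref{eq:k} with
$$
k_1\ge d_0,\qquad k_1\equiv k_2\equiv2\bmod4,\qquad k_3,\,k_4\text{ odd}.
$$
We choose $s_1,\dots,s_4$ successively and generally, in the space $V_i$ of elements of degree $2k_i$ of $A_{i-1}$.

\emph{Smoothness.} For $i=1,2$, the space $V_i$ contains $R_{2k_i}$, and so has no common zero on $U(A_{i-1})$. In particular $s_1$ and $s_2$ have no common zero over $D$. For $i=3,4$, the space $V_i$ contains
$$
R_{2k_i},\qquad R_{2k_i-k_1}z_1,\qquad R_{2k_i-k_2}z_2 .
$$
The first of these has no common zero over $Z^\circ$, and the other two have no common zero over $D$. By Bertini's theorem and induction, $s_i=0$ is a smooth non-empty divisor on $U(A_{i-1})$. Hence $U(A_i)$ is smooth and irreducible. Being Cohen--Macaulay, $A_i$ is a normal domain.

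A point of $U(A_4)$ with non-trivial stabilizer lies over $D$ and is fixed by $-1\in\Gm$. Since $k_3$ and $k_4$ are odd, $s_3$ and $s_4$ vanish there. The inverse image of $D$ in $\Proj A_3$ is a curve. The general $s_3$ vanishes at finitely many of its points, and the general $s_4$ vanishes at none of these. So $\Gm$ acts freely on $U(A_4)$. Thus $X:=\Proj A_4$ is smooth, $\LLL_X:=\OOO(1)$ is an ample line bundle, and $A(X,\LLL_X)=A_4$.

\emph{The fundamental group.} Let $X_i^\circ$ be the inverse image of $Z^\circ$ in $\Proj A_i$. It is smooth, as $\Gm$ acts freely over $Z^\circ$. We use the Lefschetz theorem of \cite[Part II, \S1.2]{GM}: if $W$ is a smooth connected variety of dimension at least $3$ and $W\to\P^N$ is a morphism with finite fibers, then the inverse image of a general hyperplane has the same fundamental group as $W$, via the inclusion.

Let $W$ be the total space of $\OOO(k_i)$ over $X_{i-1}^\circ$. Consider the linear system on $W$ of all forms
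$$
cz_i^2+c'z_i+c''\qquad(c\in\C,\ \ c',c''\in A_{i-1})
$$
of degree $2k_i$. It has no base points. The morphism it defines has finite fibers. Indeed, $R_{2k_i}$ embeds $Z^\circ$, and a suitable ratio $c'z_i/c''$ is a coordinate on any given fiber of $W\to X_{i-1}^\circ$. After completing the square, a general member becomes $X_i^\circ$ for a general $s_i$. Hence the projections induce isomorphisms
$$
\pi_1(X_4^\circ)\cong\dots\cong\pi_1(X_0^\circ)=\pi_1(Z^\circ).
$$

No $s_i$ vanishes identically on a divisor lying over $D$. By \eqref{eq:local}, the map $X\to Z$ therefore has ramification index $4$ along every curve over $D$. Consequently $\pi_1(X)\cong\Gamma$, which is trivial by Lemma~\ref{lem:Gamma}.

\emph{Conjugates.} Properties (2) and (4) of Proposition~\ref{prop:arr} are combinatorial, so the whole argument applies to each of the finitely many conjugates $\AAA^\sigma$. At each step it suffices that $s_i^\sigma$ lie in a dense Zariski open subset of $V_i^\sigma$ for each of them. The $F$-rational points are Zariski dense in $V_i$. So we can choose every $s_i$ over $F$ and satisfy all these conditions at once.
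\end{proof}

\begin{remark}\label{rem:betti}
We have $p_g(X)\ge\dim R_a>0$, and the Picard number of $X$ is at least that of $Z$. Hence $b^+(X)\ge3$ and $b^-(X)\ge2$.
\end{remark}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:tower}}\label{sec:proofs}

Until the end of \S\ref{subsec:prooftower}, let $\AAA$ and $X$ be as in Theorem~\ref{thm:tower}. By Lemma~\ref{lem:adj} we have $\omega_X\cong\LLL_X^a$. Let $\CCC$ be the connected component of $X$. By a \emph{family} we mean a flat projective morphism $\YYY\to S$ to a smooth connected complex curve, whose closed fibers are canonical surfaces in $\CCC$. Any two points of $\CCC$ are joined by a chain of families.

\subsection{Preliminaries}

\begin{lemma}\label{lem:root}
{\rm (1)} Every $Y\in\CCC$ has a unique line bundle $\LLL_Y$ with $\LLL_Y^a\cong\omega_Y$.

{\rm (2)} For a family $\YYY\to S$, the bundle $\omega_{\YYY/S}$ has an $a$-th root over an \'etale neighborhood of any given point of $S$. Over a finite extension of $\C(S)$, the canonical bundle of the generic fiber has at most one $a$-th root.
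\end{lemma}

\begin{proof}
By simultaneous resolution \cite{Ar74}, the minimal resolution $\widetilde Y$ is diffeomorphic to $X$, compatibly with the canonical classes. So $H^1(Y,\OOO)=0$, the group $\Pic(Y)\subset\Pic(\widetilde Y)$ is torsion-free, and $\omega_{\widetilde Y}$ has an $a$-th root. This root has degree $0$ on the exceptional curves. It descends to $Y$ because the singularities are rational. This proves (1).

Let $Y$ be a fiber of the family. Since $H^1(Y,\OOO)=0$, a line bundle on an infinitesimal neighborhood of $Y$ is determined by its restriction to $Y$. The obstruction to extending $\LLL_Y$ by one more order lies in $H^2(Y,\OOO)$. Its $a$-th multiple is the obstruction for $\omega$, which is zero. Hence $\LLL_Y$ extends formally, and then over an \'etale neighborhood, by Grothendieck's existence theorem and \cite{Ar69}. After shrinking, the $a$-th power of the extension is $\omega_{\YYY/S}$.

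Two roots on the generic fiber spread out over an open part of a curve. They agree on all its closed fibers by (1), and so they are isomorphic.
\end{proof}

Let $\Lambda$ be the local ring of a smooth complex curve at a closed point, with uniformizer $\tau$ and fraction field $K$. By a \emph{stable model} we mean a pair $(\YYY,\Delta)$ with the following properties.
\begin{itemize}
\item $\YYY$ is normal, flat and projective over $\Lambda$, with reduced and irreducible special fiber $Y'$.
\item $\Delta$ is a $\Q$-divisor not containing $Y'$. We do not require it to be effective.
\item $K_\YYY+\Delta$ is $\Q$-Cartier and ample, and $(\YYY,\Delta+Y')$ is log canonical.
\end{itemize}
The following uniqueness statement is standard; compare \cite[Chap.~2]{Kol}.

\begin{lemma}\label{lem:unique}
An isomorphism over $K$ between the generic fibers of two stable models that respects the divisors extends to an isomorphism of the models.
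\end{lemma}

\begin{proof}
Let $m$ be sufficiently divisible. Consider the rational $m$-canonical forms on $\YYY$ whose divisor is at least $-m\Delta$ on the generic fiber. Such a form is a section of $m(K_\YYY+\Delta+Y')$ if and only if it has a pole of order at most $m$ along every divisorial valuation dominating $\Lambda$. Indeed, $Y'$ gives one such valuation, and the converse is log canonicity. So these spaces of sections depend only on the generic fiber and its divisor. The scheme $\YYY$ is the $\Proj$ of their direct sum.
\end{proof}

\subsection{From a closed fiber to the generic fiber}

\begin{proposition}\label{prop:generic}
Let $\YYY\to S$ be a family, and let $Y$ be its fiber over a point $0\in S$. Suppose that $A(Y,\LLL_Y)$ is a tower over $R$. Then there exist a finite extension $K$ of $\C(S)$ and an $a$-th root $\LLL$ of $\omega_{\YYY_K}$ such that $A(\YYY_K,\LLL)$ is a tower over $R\otimes K$.
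\end{proposition}

\begin{proof}
By Lemma~\ref{lem:root}, we may assume that $\omega_{\YYY/S}$ has an $a$-th root $\LLL$. Let $\Lambda:=\OOO_{S,0}$ and $B:=A(\YYY_\Lambda,\LLL)$. The graded pieces of $B$ are finite free $\Lambda$-modules. By the vanishing in Lemma~\ref{lem:adj}, we have $B/\tau B=A(Y,\LLL_Y)$.

Let $R=\C[\xi]/(g_1,\dots,g_r)$ be the presentation used in \eqref{eq:k}, where $\xi$ is a tuple of variables. Then
$$
B/\tau B=\C[\xi,z_1,\dots,z_4]\big/(g_1,\dots,g_r,\ z_1^2-s_1,\dots,z_4^2-s_4).
$$
By flatness and Nakayama's lemma, the generators and relations lift homogeneously to a presentation
$$
B=\Lambda[\xi,z_1,\dots,z_4]\big/(G_1,\dots,G_r,\ \Phi_1,\dots,\Phi_4).
$$
By \eqref{eq:k}, the $G_j$ involve only $\xi$, and $\Phi_i$ involves only $\xi,z_1,\dots,z_i$. Moreover $\Phi_i$ is quadratic in $z_i$, and its leading coefficient is a unit of $\Lambda$. Completing squares, we see that $B$ is obtained from
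$$
\RRR:=\Lambda[\xi]/(G_1,\dots,G_r)
$$
by successively adjoining square roots of degrees $k_1,\dots,k_4$. In particular $\RRR$ is a direct summand of $B$. Hence it is flat over $\Lambda$, and $\RRR/\tau\RRR=R$.

Spread $\RRR$ out to a flat graded algebra over an affine neighborhood of $0$. We claim that $\RRR_s\cong R$ for $s$ in a small disc around $0$. By flatness, $U(\RRR)\to S$ is smooth along $U(R)$. At a point of $U(R)$ lying over $D$, the stabilizer can be linearized on a holomorphic slice. By \eqref{eq:local}, the slice has coordinates $(v,y,\tau)$ such that the stabilizer acts faithfully on $v$ and trivially on $y$ and $\tau$. The quotient has coordinates $(v^4,y,\tau)$. Near the remaining points of $U(R)$, the action is free.

Since $\Proj\RRR\to S$ is proper, these charts cover all fibers over a small disc. So $U(\RRR_s)$ is smooth, with stabilizers as in Lemma~\ref{lem:char}, and the quotients form a smooth family of pairs $(Z_s,D_s)$. By Lemma~\ref{lem:rigidpair} we have $(Z_s,D_s)\cong(Z,D)$.

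The Cohen--Macaulay property is open in flat families, and the relative dualizing module then commutes with base change. By Lemma~\ref{lem:Gor} and Nakayama's lemma, $\RRR_s$ is therefore Gorenstein with canonical module generated in degree $-1$, for $s$ near $0$. It is normal, being smooth outside one point. Lemma~\ref{lem:char} proves the claim.

The scheme of graded isomorphisms from $R$ to the fibers of $\RRR$ is of finite type over $S$. Its image contains a disc, so it dominates $S$. Thus it has a point over a finite extension $K$ of $\C(S)$, and $B\otimes_\Lambda K$ is a tower over $R\otimes K$.
\end{proof}

\subsection{From the generic fiber to a closed fiber}

\begin{proposition}\label{prop:special}
Let $\YYY\to\Spec\Lambda$ be the localization of a family at a closed point, with special fiber $Y'$, and let $\LLL$ be an $a$-th root of $\omega_{\YYY/\Lambda}$. If $A(\YYY_K,\LLL)$ is a tower over $R\otimes K$, then $A(Y',\LLL)$ is a tower over $R$.
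\end{proposition}

\begin{proof}
Let $A_0\subset\dots\subset A_4=A(\YYY_K,\LLL)$ be the tower. Denote by $\iota_i$ the involution $z_i\mapsto-z_i$ of $A_i$, whose ring of invariants is $A_{i-1}$. The surfaces $Y_i:=\Proj A_i$ are normal, and $\pi_i:Y_i\to Y_{i-1}$ is the quotient by $\iota_i$. Let $H_i$ be the pull-back of $H$ to $Y_i$. With $\zeta_i=z_iT^{-k_i}$ and $a_i:=1+k_1+\dots+k_i$, define
$$
\Delta_i:=a_iH_i-\dv(\eta/\zeta_1\cdots\zeta_i)\ \text{ on }Y_i,\qquad
S_i:=k_iH_{i-1}+\tfrac12\dv(\zeta_i^2)\ \text{ on }Y_{i-1}.
$$
Then $\Delta_0=\frac34D$, and $\Delta_4=0$ by Lemma~\ref{lem:adj}. The divisor $\Delta_i$ is $\iota_i$-invariant. The divisor $S_i$ is effective, because its pull-back to $Y_4$ is the divisor of the section $z_i$. Take $K_{Y_i}$ to be the divisor of the pull-back of the form $\eta/\zeta_1\cdots\zeta_{i-1}$ that defines $K_{Y_{i-1}}$. Then the definitions give
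\begin{equation}\label{eq:crepant}
K_{Y_i}+\Delta_i=\pi_i^*(K_{Y_{i-1}}+\Delta_{i-1}+S_i),
\end{equation}
and also
\begin{equation}\label{eq:prop}
K_{Y_{i-1}}+\Delta_{i-1}\sim_\Q a_{i-1}H_{i-1},\qquad S_i\sim_\Q k_iH_{i-1}.
\end{equation}

\emph{Step 1.} We construct, by descending induction, stable models $(\YYY_i,\Delta_i)$ of $(Y_i,\Delta_i)$. Here a divisor and its closure are denoted by the same letter. The pair $(\YYY,Y')$ is log canonical by inversion of adjunction \cite[Theorem~5.50]{KM}. So we can take $\YYY_4:=\YYY$.

Suppose that $\YYY_i$ has been constructed, with special fiber $Y_i'$. By Lemma~\ref{lem:unique}, the involution $\iota_i$ extends to $\YYY_i$. Let $\YYY_{i-1}$ be the quotient. It is normal, and its special fiber $Y'_{i-1}=Y'_i/\iota_i$ is reduced and irreducible. The function $\tau$ is a uniformizer along both special fibers, so the quotient map is not ramified along $Y_i'$. Hence \eqref{eq:crepant} extends to
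$$
K_{\YYY_i}+\Delta_i+Y'_i=\pi_i^*(K_{\YYY_{i-1}}+\Delta_{i-1}+S_i+Y'_{i-1}).
$$
By \cite[Proposition~5.20]{KM}, the divisor $N:=K_{\YYY_{i-1}}+\Delta_{i-1}+S_i$ is $\Q$-Cartier, and the pair $(\YYY_{i-1},\Delta_{i-1}+S_i+Y'_{i-1})$ is log canonical. Also $N$ is ample, since its pull-back is.

The only vertical prime divisor on $\YYY_{i-1}$ is principal. So \eqref{eq:prop} implies
$$
K_{\YYY_{i-1}}+\Delta_{i-1}\sim_\Q\frac{a_{i-1}}{a_i}N,\qquad S_i\sim_\Q\frac{k_i}{a_i}N
$$
on all of $\YYY_{i-1}$. Thus both divisors are $\Q$-Cartier and ample. Removing the effective divisor $S_i$ preserves log canonicity. Hence $(\YYY_{i-1},\Delta_{i-1})$ is a stable model.

The constant pair $(Z,\frac34D)\times\Spec\Lambda$ is also a stable model of $(Y_0,\Delta_0)$. By Lemma~\ref{lem:unique}, we have $\YYY_0=Z\times\Spec\Lambda$.

\emph{Step 2.} By Lemma~\ref{lem:adj}, the closure of $H_4$ in $\YYY$ differs from the divisor of the rational section $T$ of $\LLL$ by a multiple of the principal divisor $Y'$. So this closure represents $\LLL$. For a homogeneous element $gT^d\in A_4$, let $\mathrm{v}(gT^d)$ be the order of $g$ along $Y'$. Then $B:=A(\YYY,\LLL)$ is identified with the graded subring of $A_4$ defined by $\mathrm{v}\ge0$.

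Let $B_i:=B\cap A_i$. The finite morphism $\YYY\to\YYY_i$ maps $Y'$ onto $Y'_i$. Hence $B_i$ is the subring of $A_i$ defined by having no pole along $Y'_i$. By Step~1, it follows that $B_i$ is stable under $\iota_i$, and that $B_0=R\otimes\Lambda$.

Multiplying $z_i$ by a power of $\tau$, we may assume $\mathrm{v}(z_i)=0$. Let $c+c'z_i\in B_i$ be homogeneous, with $c,c'\in A_{i-1}$. Applying $\iota_i$ shows that $c$ and $c'z_i$ lie in $B_i$. Since $\mathrm{v}$ is additive on products, $c'$ also lies in $B_i$. Therefore
$$
B_i=B_{i-1}\oplus B_{i-1}z_i,\qquad z_i^2\in B_{i-1},
$$
and $B/\tau B$ is a tower over $R$.

The restriction map $B/\tau B\to A(Y',\LLL)$ is injective. It is bijective in large degrees by Serre's vanishing theorem. A tower has depth $3$, so it has no non-split extension by a module of finite length. Since $A(Y',\LLL)$ has no non-zero submodule of finite length, the map is bijective.
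\end{proof}

\subsection{Proof of Theorem~\ref{thm:tower}}\label{subsec:prooftower}
The assertions on the line bundles follow from Lemmas~\ref{lem:adj} and~\ref{lem:root}. Let $\YYY\to S$ be a family in which one closed fiber $Y$ has $A(Y,\LLL_Y)$ a tower over $R$. It is enough to prove the same for the fiber over any point $s\in S$.

Let $K$ be the field given by Proposition~\ref{prop:generic}. Choose a point over $s$ on the normalization of $S$ in $K$. After passing to an \'etale neighborhood of this point, Lemma~\ref{lem:root} provides an $a$-th root of the relative canonical bundle. By the uniqueness in the same lemma, it agrees on the generic fiber with the root of Proposition~\ref{prop:generic}. Now Proposition~\ref{prop:special} applies. \qed

\subsection{Proof of Theorem~\ref{thm:main}}\label{subsec:proofmain}
Write $F=\Q(\alpha)$ with $\alpha\neq0,1$. Let $\AAA$ be given by Proposition~\ref{prop:arr}, and let $X$ be given by Proposition~\ref{prop:exist}. The canonical class of $X$ is ample by Lemma~\ref{lem:adj}, and assertion (1) holds by construction. If $\sigma$ is the identity on $F$, then $X^\sigma\cong X$.

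Conversely, suppose that $X^\sigma$ is deformation equivalent to $X$. The canonical bundle of $X^\sigma$ has the unique $a$-th root $\LLL_X^\sigma$. The ring $A:=A(X^\sigma,\LLL_X^\sigma)$ is a tower over $R^\sigma$ by construction, and a tower over $R$ by Theorem~\ref{thm:tower}. By \eqref{eq:k}, the base ring of a tower is the subalgebra generated by the elements of degree less than $k_1$. Hence $R\cong R^\sigma$ as graded $\C$-algebras. By \S\ref{subsec:R}, we obtain $(Z,D)\cong(Z^\sigma,D^\sigma)$.

By Lemma~\ref{lem:isom}, some projective transformation takes $\AAA$ to $\AAA^\sigma$. It preserves multiplicities, so by Proposition~\ref{prop:arr}(3) it sends $P_i$ to $P_i^\sigma$ for $i=1,\dots,4$. The ordered quadruples $(0,1,\alpha,\infty)$ and $(0,1,\sigma(\alpha),\infty)$ therefore have the same cross-ratio. Hence $\sigma(\alpha)=\alpha$, and $\sigma$ is the identity on $F$. \qed

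\begin{thebibliography}{99}

\bibitem{Ar69} M.~Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES \textbf{36} (1969), 23--58.

\bibitem{Ar74} M.~Artin, \emph{Algebraic construction of Brieskorn's resolutions}, J. Algebra \textbf{29} (1974), 330--348.

\bibitem{BCG} I.~Bauer, F.~Catanese and F.~Grunewald, \emph{Faithful actions of the absolute Galois group on connected components of moduli spaces}, Invent. Math. \textbf{199} (2015), 859--888.

\bibitem{Ca86} F.~Catanese, \emph{Connected components of moduli spaces}, J. Differential Geom. \textbf{24} (1986), 395--399.

\bibitem{Ca03} F.~Catanese, \emph{Moduli spaces of surfaces and real structures}, Ann. of Math. \textbf{158} (2003), 577--592.

\bibitem{CW} F.~Catanese and B.~Wajnryb, \emph{Diffeomorphism of simply connected algebraic surfaces}, J. Differential Geom. \textbf{76} (2007), 177--213.

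\bibitem{De} M.~Demazure, \emph{Anneaux gradu\'es normaux}, in: Introduction \`a la th\'eorie des singularit\'es II, Travaux en Cours \textbf{37}, Hermann, 1988, 35--68.

\bibitem{EV} R.~W.~Easton and R.~Vakil, \emph{Absolute Galois acts faithfully on the components of the moduli space of surfaces: a Belyi-type theorem?}, Int. Math. Res. Not. (2007), no.~20.

\bibitem{Fr} M.~H.~Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.

\bibitem{Gi} D.~Gieseker, \emph{Global moduli for surfaces of general type}, Invent. Math. \textbf{43} (1977), 233--282.

\bibitem{GJ} G.~Gonz\'alez-Diez and A.~Jaikin-Zapirain, \emph{The absolute Galois group acts faithfully on regular dessins and on Beauville surfaces}, Proc. Lond. Math. Soc. \textbf{111} (2015), 775--796.

\bibitem{GM} M.~Goresky and R.~MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

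\bibitem{KK} V.~Kharlamov and Vik.~S.~Kulikov, \emph{On real structures of rigid surfaces}, Izv. Math. \textbf{66} (2002), 133--150.

\bibitem{Ko} K.~Kodaira, \emph{On stability of compact submanifolds of complex manifolds}, Amer. J. Math. \textbf{85} (1963), 79--94.

\bibitem{Kol} J.~Koll\'ar, \emph{Families of varieties of general type}, Cambridge University Press, 2023.

\bibitem{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem{Ma} M.~Manetti, \emph{Iterated double covers and connected components of moduli spaces}, Topology \textbf{36} (1997), 745--764.

\bibitem{Mn} N.~E.~Mn\"ev, \emph{The universality theorems on the classification problem of configuration varieties and convex polytopes varieties}, Lecture Notes in Math. \textbf{1346}, Springer, 1988, 527--543.

\bibitem{Se} J.-P.~Serre, \emph{Exemples de vari\'et\'es projectives conjugu\'ees non hom\'eomorphes}, C. R. Acad. Sci. Paris \textbf{258} (1964), 4194--4196.

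\bibitem{Va} R.~Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. \textbf{164} (2006), 569--590.

\bibitem{Wa} C.~T.~C.~Wall, \emph{On the orthogonal groups of unimodular quadratic forms}, Math. Ann. \textbf{147} (1962), 328--338.

\end{thebibliography}

\end{document}
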